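# A simple Noetherian domain with a right ideal that needs three generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over every finite field there is a simple, left and right Noetherian domain $R$ with a projective right ideal that cannot be generated by two elements. This disproves the two-generator conjecture for simple Noetherian rings. As a consequence, $R$ has a finitely generated torsion module that is not cyclic, and Stafford's identity $1=dr+Fds$ fails in $R$. The proof constructs $R$ from a direct limit of coherent rings with a rank function. Modules of negative rank are either annihilated by a universal localization or brought to rank zero by a one-point extension. Two finiteness arguments give the ascending chain condition, and a class in $K_0$ obstructs generation by two elements.

## 1 Introduction

Let $R$ be a simple Noetherian ring of finite Krull dimension $n$. Stafford proved in 1976 that every right ideal of $R$ can be generated by $n+1$ elements [15, Cor. 1.5]. For the Weyl algebras in characteristic zero he lowered this bound to two, and he conjectured that every nonzero $d$ satisfies an identity
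$$1=dr+Fds \tag{1.1}$$
[16]. Albert, Moser and Philipp [1] recently proved this identity. It makes every finitely generated torsion module cyclic. That in turn gives two generators for every right ideal $\mathfrak a$, because $\mathfrak a/xR$ is torsion for $0\ne x\in\mathfrak a$.

Behind these results lies the conjecture that simplicity alone suffices, so that every one-sided ideal of every simple Noetherian ring is generated by two elements (see [5]). We disprove it:

**Theorem 1.1.** *For every finite field $k$ there is a simple, left and right Noetherian domain $R$ with centre $k$ that has a projective right ideal and a projective left ideal, neither of which can be generated by two elements. The global dimension and both Krull dimensions of $R$ equal $2$.*

Stafford's bound is therefore attained in dimension two, the smallest dimension in which the conjecture can fail.

*Proof sketch:* We start from $k\times k$, give its two indecomposable projectives $P$ and $I$ rank one, and enlarge the ring infinitely often. The class $2[P]-[I]$ is never allowed to become the class of a projective module, so there is never a surjection $P^2\to I$.

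Section 2 introduces the rings that occur along the way. They have modules of negative rank, which must disappear in the limit. In Section 3 we adjoin a new projective module, which can serve as a missing syzygy of a simple module of rank $-1$. In Section 4 we annihilate negative modules by localization, and we show that this is harmless for $2[P]-[I]$ unless the module has a quotient of rank $-1$ and projective dimension one. Section 5 shows that alternating the two operations makes any given module nonnegative after finitely many rounds. Section 6 proves that the limit is Noetherian. In Section 7 we show that the endomorphism ring of $P$ has the stated properties, and deduce that cyclicity and (1.1) fail (Corollary 7.2).

### 1.1 Related literature

Bellamy [3] surveys Stafford's results on generators. Caro and Levcovitz [5] extend the two-generator theorem to differential operators over Laurent series fields and record the general conjecture. The paper [1] also reports (1.1) for differential operators on smooth affine varieties and for a class of simple filtered algebras, all in characteristic zero. We know of no earlier simple Noetherian ring with a one-sided ideal that needs three generators. The constructions of Stafford and Warfield [17] include simple Noetherian domains with prescribed Grothendieck group, but those domains are hereditary, so their right ideals have two generators.

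Our tools come from the theory of firs and universal constructions of Cohn, Bergman and Schofield [6, 4, 13]. Building Noetherian domains as limits of free constructions goes back to Cohn and Schofield [7]. Axiom (R2) below is a form of the law of nullity studied by Dicks and Sontag [8], and stability is used in the sense of King [11]. The description of a localization by iterated universal extensions follows [9, 14]. The rule that decides which modules survive was suggested by Hrushovski's predimension constructions [10]. Using a class of positive rank that is not represented by a projective is an idea familiar from Villadsen's simple $C^*$-algebras [18].

## 2 Preliminaries

**Notation 2.1.** Throughout, $k$ is a finite field and rings are countable $k$-algebras. Unless we say otherwise:

- modules are finitely presented right modules;
- submodules and projectives are finitely generated;
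- quotients are taken by such submodules.

We write $A^*=\operatorname{Hom}(A,\Lambda)$. Every construction has a mirror image for left modules.

**Definition 2.2.** Let $\theta\colon K_0(\Lambda)\to\mathbb Z$ be a homomorphism that is positive on nonzero projectives, and put $\theta(A^*)=\theta(A)$. Suppose that

**(R1)** every left or right module has a projective resolution of length at most $2$.

Then $\Lambda$ is coherent, and $\theta$ extends to an additive function on modules, the *rank*. We call a module $X$

- *nonpositive* if all its quotients have rank $\le0$;
- *negative* if all its nonzero quotients have rank $<0$, so that $0$ counts as negative;
- *nonnegative* if all its submodules have rank $\ge0$;
- *semistable* if it is nonnegative of rank $0$;
- *stable* if it is nonzero of rank $0$ and all its nonzero proper submodules have positive rank.

The ring $\Lambda$ is *ranked* if, on both sides, the following also hold.

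**(R2)** If $Y$ is a submodule of a projective $A$, the inclusion factors as $Y\to C\to A$ with $C$ projective and $\theta(C)\le\theta(Y)$.

**(R3)** Every module has only finitely many nonpositive submodules.

A class in $K_0(\Lambda)$ is *effective* if it is the class of a projective.

The nonpositive modules and the negative modules are each closed under quotients and extensions. There is no nonzero map from a negative module to a nonnegative one. Semistable modules are nonpositive, and they are closed under kernels, cokernels and extensions. By (R3), each has a finite filtration with stable factors.

**Lemma 2.3.** *Let $\Lambda$ be ranked.*

*(a) Nonzero submodules of projectives have positive rank. Hence nonpositive modules have no nonzero maps to projectives, and a nonzero map from a projective of rank one to a projective is injective.*

*(b) Every module $X$ has a largest negative submodule $X^-$, and $X/X^-$ is nonnegative.*

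*(c) If $X$ is nonpositive, then $\operatorname{Hom}(X,Y)$ is finite for every $Y$.*

*Proof.* Part (a) follows from (R2).

(b) The submodule $X^-$ exists by (R3), and $X/X^-$ has no nonzero negative submodule. It remains to find one in any $Y$ with $\theta(Y)<0$. If a projective $A$ maps onto $Y$, every quotient of $Y$ has rank at most $\theta(A)$ by (a). So the ranks of the submodules of $Y$ have a minimum, which is negative. The submodules attaining it are nonpositive, hence finite in number, and a minimal one is negative.

(c) The graph of a map is a nonpositive submodule of $X\oplus Y$. ∎

**Lemma 2.4.** *Given (R1), axiom (R2) for right modules implies (R2) for left modules.*

*Proof.* A submodule of a left projective is the image of $f^*$ for some map $f\colon B\to A$ of right projectives. By (R1), $\ker f^*=K^*$ with $K$ projective. The dual map $g\colon A\to K$ satisfies $gf=0$, and every map from $A$ to a projective that kills $f$ factors uniquely through $g$.

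Factor the inclusion of $\operatorname{im}g$ as $\operatorname{im}g\to C\to K$ according to (R2). The composite $A\to C$ factors through $g$, and uniqueness makes $K$ a summand of $C$. Hence $\theta(K)\le\theta(\operatorname{im}g)$. The projective $D=\ker g$ therefore satisfies
$$\theta(D)\le\theta(A)-\theta(K)=\theta(\operatorname{im}f^*).$$
Finally, $f^*$ factors as $A^*\to D^*\to B^*$, and the first map kills $K^*$. ∎

**Lemma 2.5.** *Let $\Lambda$ be ranked, and let $\alpha\colon E\to B$ be a map of projectives with negative cokernel $N$. Then $\alpha^*$ is injective, and nonzero submodules of $\operatorname{coker}\alpha^*$ have positive rank.*

*Proof.* We have $\ker\alpha^*=\operatorname{Hom}(N,\Lambda)=0$. Suppose $B^*\subseteq Y\subseteq E^*$ with $\theta(Y)\le\theta(B)$. By (R2), the inclusion of $Y$ factors through an injection $Y\to C^*$ with $C$ projective and $\theta(C)\le\theta(B)$. Dually, $\alpha$ factors as $E\to C\to B$.

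The cokernel of $C\to B$ is a quotient of $N$ of rank $\ge0$, so it vanishes. Comparing ranks, $C\to B$ is an isomorphism. So the composite $B^*\to Y\to C^*$ is an isomorphism, and $Y=B^*$. ∎

## 3 Adjoining a projective module

Let $\Lambda$ be ranked. We enlarge it to a one-point extension
$$\Lambda'=\begin{pmatrix}\Lambda&L\\0&\Delta\end{pmatrix},$$
where $\Delta$ is a finite field and $L$ is a $\Lambda$–$\Delta$-bimodule, and we give the new projective a rank $r\ge1$. Two types are needed.

**Type I.** Let $E$ be projective and let $r\geq1$ be arbitrary. Take $\Delta=k$ and $L=E^*$. Then $V\otimes L=\operatorname{Hom}(E,V)$.

**Type II.** Let $N$ be a simple module with $\theta(N)=-1$ and a projective resolution $0\to E\to B\to N\to0$. Take $\Delta=\operatorname{End}N$, which is finite by Lemma 2.3(c), together with $L=\operatorname{Ext}^1(N,\Lambda)$ and $r=1$. The resolution $0\to B^*\to E^*\to L\to0$ gives
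$$V\otimes L=\operatorname{Ext}^1(N,V),\qquad \operatorname{Tor}_1(V,L)=\operatorname{Hom}(N,V).$$

A right $\Lambda'$-module is a pair $(V,W)$ with a $\Delta$-linear map $V\otimes L\to W$. Base change is the functor $FV=(V,V\otimes L)$, which is left adjoint to $(V,W)\mapsto V$. The projectives are the modules $FA\oplus S^a$, where $A$ is projective and $S=(0,\Delta)$. We put $\theta(FA)=\theta(A)$ and $\theta(S)=r$.

A left $\Lambda'$-module is a pair $(V,W)$ with a map $L\otimes_\Delta W\to V$. Base change of left modules is $V\mapsto(V,0)$, and $S^*=(L,\Delta)$.

Put $h(V)=\dim_\Delta\operatorname{Tor}_1(V,L)$. It is finite, and it vanishes in type I and on nonnegative modules. In type II, the sum $\operatorname{soc}_NV$ of all copies of $N$ in $V$ is isomorphic to $N^{h(V)}$.

**Lemma 3.1.** *The ring $\Lambda'$ satisfies (R1). Every right module has the form $FV/U\oplus S^c$ with $U\subseteq V\otimes L$ a finite subspace, and*
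$$\theta(FV)=\theta(V)+h(V). \tag{3.1}$$

*Proof.* A left module $(V,W)$ is an extension of copies of $(0,\Delta)=S^*/(L,0)$ by $(V,0)$. Since $\operatorname{pd}L\le1$, this gives (R1) on the left.

On the right, consider a map $FA\oplus S^a\to FA'\oplus S^b$ with first component $f\colon A\to A'$. Its cokernel has the stated form. The module $K=\ker f$ is projective, and $FK$ embeds in $FA$ because $h(A/K)=0$. So the kernel of the map is $FK\oplus S^c$ with $c\le a+h(\operatorname{coker}f)$, which proves (R1).

Applying $F$ to a projective resolution of $V$ gives a complex with homology $FV$ in degree $0$, $S^{h(V)}$ in degree $1$, and none elsewhere. This proves (3.1). ∎

In type II, the module $G=FN$ has rank $0$ and its proper submodules are sums of copies of $S$. So $G$ is stable.

A submodule $Y=(V',W')$ of any right $\Lambda'$-module splits as $Y_0\oplus S^i$, where $Y_0$ is the image of $FV'$. If $Y$ is nonpositive, then $i=0$.

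**Lemma 3.2.** *Let $V'\subseteq V$, and let $Y_0$ be the image of $FV'$ in $FV$. In type I, $Y_0\cong FV'$. In type II, define $V''$ by $V''/V'=\operatorname{soc}_N(V/V')\cong N^j$. Then there is an exact sequence*
$$0\to Y_0\to FV''\to G^j\to0,$$
*and the inclusion of $Y_0$ in $FV$ factors through $FV''$.*

*Proof.* In type I the functor $F$ is exact. In type II, the kernels of $FV'\to FV''$ and $FV'\to FV$ are the images of $\operatorname{Hom}(N,V''/V')$ and $\operatorname{Hom}(N,V/V')$. These two spaces coincide. ∎

To treat both types together, we put $V''=V'$ and $j=0$ in type I.

**Proposition 3.3.** *The ring $\Lambda'$ is ranked. Moreover:*

*(a) A class in $K_0(\Lambda)$ that is not effective remains so over $\Lambda'$.*

*(b) Base change of left modules is exact and preserves ranks and lattices of submodules.*

*(c) If $V$ is a nonnegative right module, then $FV$ is nonnegative of the same rank, and $F$ keeps projective resolutions of $V$ exact.*

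*(d) In type I, every nonpositive submodule of $FV$ is $FV'$ with $V'\subseteq V$ nonpositive.*

*Proof.* Parts (a), (b) and (d) follow from the descriptions above. If $V$ is nonnegative, Lemma 3.2 gives $\theta(Y_0)=\theta(FV'')=\theta(V'')\ge0$, and (c) follows.

*Axiom (R2).* Let $Y=Y_0\oplus S^i$ be a submodule of $FA\oplus S^a$. Factor the inclusion $V''\to A$ through a projective $C$ with $\theta(C)\le\theta(V'')=\theta(Y_0)$. Then the inclusion of $Y$ factors through $FC\oplus S^i$. Lemma 2.4 gives the left-hand version.

*Axiom (R3) on the left.* Let $(V',W')\subseteq(V,W)$ be nonpositive. Since $W$ is a finite set, there are finitely many possibilities for $W'$. Let $V_0$ be the image of $L\otimes W'$. Then $(V'/V_0,0)$ is a quotient of $(V',W')$, so $V'/V_0$ is one of the finitely many nonpositive submodules of $V/V_0$.

*Axiom (R3) on the right.* A nonpositive submodule $Y$ of $FV/U\oplus S^c$ lies in $FV/U$. It is determined by its first component $V'$.

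In type I, there are finitely many possibilities for $U'=U\cap\operatorname{Hom}(E,V')$. Let $V_0$ be the sum of the images of the maps in $U'$. Then $F(V'/V_0)$ is a quotient of $Y$, so $V'/V_0$ is a nonpositive submodule of $V/V_0$. This leaves finitely many $V'$.

In type II, a basis of $U\subseteq\operatorname{Ext}^1(N,V)$ defines an extension $0\to V\to\tilde V\to N^{\dim U}\to0$. The long exact sequence shows that $FV/U$ embeds in $F\tilde V$, so we may assume $U=0$. By Lemma 3.2, $FV''$ is nonpositive. By (3.1), so is $V''$. There are thus finitely many $V''$. For each of them, $V'$ is the kernel of a map $V''\to N^j$, and $\operatorname{Hom}(V'',N)$ is finite. ∎

## 4 Removing negative modules

Our next goal is to annihilate negative modules without making any new class of rank one effective. We combine an extension of type I with a localization.

### 4.1 Localization at a stable module

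For a map $\sigma\colon S\to B$ of projectives, there is a universal homomorphism $\Lambda\to\Lambda_\sigma$ that makes $\sigma$ invertible [13, Thm. 4.1]. Suppose that $\sigma$ is injective with cokernel $T$. Then restriction identifies the category of all $\Lambda_\sigma$-modules with the full subcategory $T^\perp$ of all $\Lambda$-modules $Z$ satisfying $\operatorname{Hom}(T,Z)=0=\operatorname{Ext}^1(T,Z)$ [2, Prop. 1.7].

Assume now that $\Lambda$ is ranked, and that $\sigma$ and $\sigma^*$ are injective with stable cokernels $T$ and $T^\vee$. Call $X$ *$T$-free* if $\operatorname{Hom}(T,X)=0$. Call it *$T$-filtered* if it has a finite filtration with factors $T$. A submodule of rank $0$ in a $T$-filtered module is again $T$-filtered.

In any module $X$, repeatedly factoring out images of $T$ produces an increasing chain of nonpositive submodules. By (R3) the chain ends, at a submodule $t(X)$ with $T$-free quotient.

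**Proposition 4.1.** *The ring $\Gamma=\Lambda_\sigma$ is ranked, with $\theta(A\otimes\Gamma)=\theta(A)$ for projective $A$. The following statements hold, as do their mirror images with $T^\vee$.*

*(a) The kernel of $X\to X\otimes\Gamma$ is $t(X)$. If $X$ is $T$-free, then $\operatorname{Tor}_i(X,\Gamma)=0$ for $i\ge1$.*

*(b) If $Z\subseteq X\otimes\Gamma$ is nonpositive, its preimage $Y$ in $X$ is a nonpositive submodule that generates $Z$, and $X/Y$ is $T$-free.*

*(c) For projectives $A,A'$, the cokernel of any map $A\otimes\Gamma\to A'\otimes\Gamma$ is $C\otimes\Gamma$, where $C$ is the cokernel of some map $A\oplus S^j\to A'\oplus B^j$.*

*Proof.* Let $X$ be $T$-free. The ring $\operatorname{End}T$ is a division ring. A basis of $\operatorname{Ext}^1(T,X)$ over it defines an extension $X^{(1)}$ of a possibly infinite direct sum of copies of $T$ by $X$. This extension is $T$-free, and $\operatorname{Ext}^1(T,X)\to\operatorname{Ext}^1(T,X^{(1)})$ is zero.

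Iterate, and let $X^{(\omega)}$ be the union. It lies in $T^\perp$. Both $\operatorname{Hom}$ and $\operatorname{Ext}^1$ from $X^{(\omega)}/X$ to objects of $T^\perp$ vanish, so $X^{(\omega)}=X\otimes\Gamma$. Hence $X$ embeds in $X\otimes\Gamma$, and every finite subset of $X\otimes\Gamma$ lies in a submodule $X'\supseteq X$ with $X'/X$ $T$-filtered. We call such an $X'$ an *enlargement* of $X$. It is $T$-free, has the same rank as $X$, and satisfies $X'\otimes\Gamma=X\otimes\Gamma$.

By the mirror image, the left module $\Gamma/\Lambda$ is a directed union of $T^\vee$-filtered modules. We have $\operatorname{Tor}_1(X,T^\vee)=\operatorname{Hom}(T,X)$ and $\operatorname{pd}T^\vee\le1$. Together with $t(X)\otimes\Gamma=0$, this proves (a).

An enlargement $X'$ of a projective $A'$ has a resolution
$$0\to S^j\to A'\oplus B^j\to X'\to0, \tag{4.1}$$
in which $S^j\to B^j$ is triangular with diagonal entries $\sigma$. Any map $A\to A'\otimes\Gamma$ lands in such an $X'$, which proves (c). In particular, every $\Gamma$-module is $X\otimes\Gamma$ for some $T$-free $X$. Now (R1) follows from (a).

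*The rank.* Put $\theta(X\otimes\Gamma)=\theta(X)$ for $T$-free $X$. If $X\otimes\Gamma=Y\otimes\Gamma$ with both $T$-free, there are enlargements with $X\subseteq Y'\subseteq X'$. Since $X'/X$ is nonnegative, $\theta(Y)\ge\theta(X)$. By symmetry the rank is well defined.

Given a submodule $Z\subseteq X\otimes\Gamma$, choose an enlargement $X'$ containing generators of $Z$, and put $Y=Z\cap X'$. Applying (a) to the quotient of $X'$ by these generators shows that $Y$ is finitely generated and $X'/Y$ is $T$-free. Hence $Z=Y\otimes\Gamma$, and the rank is additive. The left and right ranks agree on $K_0(\Gamma)$, because this group is generated by induced projectives.

*Positivity and (R2).* Take $X=A'$ free and $Z\ne0$. The modules $Y\cap A'$ and $Y/(Y\cap A')\subseteq X'/A'$ have rank $\ge0$. If both had rank $0$, then $Y$ would be $T$-filtered, whereas it is $T$-free and nonzero. So $\theta(Z)>0$.

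Let $\tilde Y$ be the preimage of $Y$ in the middle term of (4.1). Factor its inclusion through a projective $C$ with $\theta(C)\le\theta(\tilde Y)=\theta(Y)+j\theta(S)$. Over $\Gamma$, the map from $S^j$ to the middle term splits, so $S^j\otimes\Gamma$ is a summand of $C\otimes\Gamma$. The inclusion of $Z$ factors through the projective $(C\otimes\Gamma)/(S^j\otimes\Gamma)$, whose rank is at most $\theta(Z)$. This proves (R2) for free modules, and hence for their summands.

*Part (b) and (R3).* Since $t(X)$ is nonpositive, we may assume that $X$ is $T$-free. Any $T$-free $Y$ with $Y\otimes\Gamma=Z$ is nonpositive, because every quotient $C$ of $Y$ satisfies
$$\theta(C)\le\theta(C/t(C))=\theta(C\otimes\Gamma)\le0.$$
Apply this to $Y=Z\cap X'$. Its image in $X'/X$ has rank $0$ and is therefore $T$-filtered. So $(Z\cap X)\otimes\Gamma=Z$, and $Z\cap X$ is nonpositive too. The quotient $X/(Z\cap X)$ embeds in a $\Gamma$-module and so is $T$-free. This proves (b), which implies (R3). ∎

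### 4.2 Tame homomorphisms

**Definition 4.2.** A unital homomorphism $\Lambda\to\Gamma$ of ranked rings that preserves ranks of projectives is *tame* if the following hold for every left or right module $X$.

**(T1)** The kernel of $X\to X\otimes\Gamma$ is a negative submodule.

**(T2)** If $Z\subseteq X\otimes\Gamma$ is nonpositive, its preimage $Y$ in $X$ is a nonpositive submodule that generates $Z$, and $\operatorname{Tor}_1(X/Y,\Gamma)=0$.

If $X$ embeds in $X\otimes\Gamma$, then $\operatorname{Tor}_1(X,\Gamma)=0$ by (T2). By (T1) this applies to all nonnegative modules, and in particular to syzygies. So the higher Tor groups of such an $X$ vanish too, and $\theta(X\otimes\Gamma)=\theta(X)$. In (T2) we therefore have
$$Z=Y\otimes\Gamma,\qquad X/Y\subseteq(X\otimes\Gamma)/Z,\qquad\theta(X/Y)=\theta\bigl((X\otimes\Gamma)/Z\bigr). \tag{4.2}$$
Taking $Z=(X\otimes\Gamma)^-$ shows that base change preserves nonnegative modules and negative modules. Moreover, if $X$ is nonnegative, all semistable submodules of $X\otimes\Gamma$ are induced from semistable submodules of $X$.

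**Lemma 4.3.** *Composites of tame maps are tame. If $\Gamma_0\to\Gamma_1\to\cdots$ are tame, then the direct limit $\Gamma$ is ranked and each $\Gamma_n\to\Gamma$ is tame.*

*Proof.* For a composite, (T2) follows by taking preimages twice. The kernel $Y$ in (T1) has a negative base change over the middle ring. The nonnegative module $Y/Y^-$ embeds in its own base change, so it must be zero.

For the limit, let $X$ be a $\Gamma_n$-module and put $X_m=X\otimes\Gamma_m$. The kernels of $X\to X_m$ are negative, so they stabilize by (R3), say at $Y$. This gives (T1). The module $X/Y$ embeds in all its base changes, so $\operatorname{Tor}_i(X/Y,\Gamma)=0$ for $i\ge1$. Since $X\otimes\Gamma=(X/Y)\otimes\Gamma$, we obtain (R1), with the rank defined on $K_0(\Gamma)=\varinjlim K_0(\Gamma_m)$. By (T2), the kernel of $X_m\to X_{m'}$ is generated by its preimage in $X$. So $X_m$ embeds in $X\otimes\Gamma$ for large $m$.

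Let $Z\subseteq X\otimes\Gamma$ be a submodule, and choose $m$ so large that $X_m$ contains generators of $Z$. Apply the previous paragraph to the quotient of $X_m$ by these generators. It shows that $Z_m=Z\cap X_m$ is finitely generated, that $Z=Z_m\otimes\Gamma$, and that $\theta(Z)=\theta(Z_m)$. This gives (R2).

If $Z$ is nonpositive, so is $Z_m$. Indeed, a quotient $C$ of positive rank would give a nonnegative quotient $C/C^-$ of positive rank, and this keeps its rank over $\Gamma$. Now (T2) for $\Gamma_n\to\Gamma_m$ shows that the preimage of $Z$ in $X$ is nonpositive and generates $Z$. The quotient of $X$ by this preimage embeds in its base change to $\Gamma$, so the Tor condition holds. This proves (T2), and with it (R3). ∎

### 4.3 The removal step

Call a negative module $N$ *removable* if it has no quotient of rank $-1$ and projective dimension at most one. We allow $N=0$.

Let $N$ be removable, with a presentation $\alpha\colon E\to B$, where $B\ne0$. Form the extension $\Lambda'$ of type I for $E$ and $r=\theta(B)$. The nonzero element $\alpha\in\operatorname{Hom}(E,B)$ defines an injection $\sigma\colon S\to FB$. Its cokernel $T$ satisfies
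$$\operatorname{Hom}(T,(V,W))=\{\varphi\colon B\to V\mid \varphi\alpha\text{ maps to }0\text{ in }W\}. \tag{4.3}$$

The module $T$ is stable. To see this, let $Y=Y_0\oplus S^i$ be a nonzero proper submodule with first component $V'\subsetneq B$. If $\operatorname{im}\alpha\not\subseteq V'$, then $Y_0=FV'$ and $\theta(Y)>0$. Otherwise $B/V'$ is a nonzero quotient of $N$, and
$$\theta(Y_0)=\theta(V')-r=-\theta(B/V')>0.$$

The left module $T^\vee=(\operatorname{coker}\alpha^*,k)$ is generated by its second component. Its proper submodules are therefore the submodules of $\operatorname{coker}\alpha^*$. By Lemma 2.5, $\sigma^*$ is injective and $T^\vee$ is stable.

So Proposition 4.1 applies to $\Lambda'_\sigma$. Over this ring $S\cong FB$, so the identity $e$ of $\Lambda$ becomes a full idempotent. We let $\Gamma$ be the Morita equivalent ring $e\Lambda'_\sigma e$ and call $\Lambda\to\Gamma$ a *removal step*.

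**Proposition 4.4.** *(a) The map $\Lambda\to\Gamma$ is tame, and $N\otimes\Gamma=0$. All left modules, and all right modules $X$ with $\operatorname{Hom}(N,X)=0$, embed in their base changes.*

*(b) If $u\in K_0(\Lambda)$ has rank one and is not effective, then it is not effective over $\Gamma$.*

*Proof.* (a) The map $\sigma$ factors through $F\alpha$, so $\alpha$ becomes surjective and $N\otimes\Gamma=0$. By (4.3), $\operatorname{Hom}(T,FX)=\operatorname{Hom}(N,X)$. Left modules $(X,0)$ are $T^\vee$-free. Propositions 3.3 and 4.1 now give (T2) and the embeddings.

For (T1), write $t(FX)=FY$ by Proposition 3.3(d). Its quotient $F(Y/Y^-)$ is $T$-free, hence zero. So $Y$ is negative.

(b) Suppose that $u$ becomes effective. Then $u=[A]-[A']$ for projectives admitting a surjection $A\otimes\Gamma\to A'\otimes\Gamma$. By Proposition 4.1(c), there is a map
$$f\colon FA\oplus S^j\to FA'\oplus FB^j$$
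whose cokernel $C$ satisfies $C=t(C)$. Choose $A,A',j,f$ with $[A]-[A']=u$ and $j$ minimal.

The module $C$ is nonpositive, and $\theta(C)=-1+\theta(\ker f)\ge-1$. So every submodule of $C$ has rank $\ge-1$. Write $C=FC_0/U$, where $C_0$ is the cokernel of $A\to A'\oplus B^j$. The space $U\subseteq\operatorname{Hom}(E,C_0)$ is spanned by the images $w_1,\dots,w_j$ of the generators of $S^j$.

If $C_0=0$, then $u-j[B]$ is effective, and so is $u$, a contradiction. Otherwise there is a nonzero map $T\to C$. By (4.3) it is given by some $0\ne\varphi\colon B\to C_0$ with $\varphi\alpha\in U$. There are two cases.

*Case $\varphi\alpha\ne0$.* After a change of basis in $S^j$ we may assume $w_j=\varphi\alpha$. Factoring out the image of $T$ adds the relation $\varphi$ and makes the relation $w_j$ redundant. The quotient is still annihilated by the localization, and it is the cokernel of a map
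$$F(A\oplus B)\oplus S^{j-1}\to F(A'\oplus B)\oplus FB^{j-1}.$$
This contradicts the minimality of $j$.

*Case $\varphi\alpha=0$.* Then $N'=\operatorname{im}\varphi$ is a nonzero quotient of $N$. The image of $FN'$ in $C$ has rank at least $-1$ and at most $\theta(N')\le-1$. So both ranks equal $-1$. Since $C$ is nonpositive, this forces $\theta(C)=-1$, and $f$ is injective. Hence $\operatorname{pd}C_0\le1$. By (R1), the submodule $N'$ also has $\operatorname{pd}N'\le1$. This contradicts removability. ∎

**Proposition 4.5.** *Every ranked ring $\Lambda$ has a tame map $\Lambda\to\tilde\Lambda$, a direct limit of left and right removal steps, with the following property. Every nonzero negative left or right $\tilde\Lambda$-module has a simple quotient of rank $-1$ and projective dimension one.*

We call such a map a *saturation*.

*Proof.* All rings are countable, so we can arrange a sequence in which every left or right module over every term is considered at some later stage. If its base change is then negative and removable, we remove it. Lemma 4.3 applies to the limit $\tilde\Lambda$.

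A negative module $N'$ of rank $-1$ and projective dimension one keeps these properties under every removal step. Indeed, its proper submodules have rank $\ge0$, so a nonzero map from a negative module to $N'$ is surjective. Hence no removable module maps nontrivially to $N'$, and Proposition 4.4(a) applies.

Let $N\ne0$ be a negative $\tilde\Lambda$-module. Any module inducing it is negative, since nonnegative quotients survive. When that module was considered it was not removed, so it had a quotient of rank $-1$ and projective dimension one. This quotient survives, so $N$ has such a quotient too.

The kernel of a map from $N$ onto a module of rank $-1$ is nonpositive, since a quotient of it of positive rank would give a nonzero quotient of $N$ of rank $\ge0$. So $N$ has only finitely many quotients of rank $-1$. Among those of projective dimension one, choose a minimal one. It is simple, because a nonzero proper quotient of it would be negative and would yield a smaller choice. ∎

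## 5 Making every module nonnegative

From now on, a *step* is a removal step, a saturation or an extension of type II, on either side. By Sections 3 and 4, steps have two properties:

- a class of rank one that is not effective remains so;
- a nonnegative module embeds in its base change, which is nonnegative of the same rank, and its projective resolutions remain exact.

Given a finite sequence of steps, a *point* is a module $G=FN$ created by one of its extensions of type II, or a later base change of such a module.

**Lemma 5.1.** *If $G$ is a point and $\operatorname{pd}X\le1$, then $\operatorname{Hom}(G,X)=0$.*

*Proof.* When it is created, $G$ has the resolution $0\to S\to FE\to FB\to G\to0$. The dual complex is
$$0\to(B^*,0)\to(E^*,0)\to(L,\Delta).$$
It is a resolution of the left module $(0,\Delta)$, which is simple of rank $0$ and hence nonnegative. Both resolutions therefore remain exact under all later steps. So at every later stage, $\operatorname{Hom}(G,A)=\operatorname{Ext}^1(G,A)=0$ for all projectives $A$. The claim follows from a resolution of $X$. ∎

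**Proposition 5.2.** *Let $X$ be a left or right module over the last ring of a finite sequence of steps. After finitely many further steps, $X$ becomes nonnegative.*

*Proof.* We treat right modules. For a negative module $M$, let $\Omega(M)$ be the set of quotients $C$ of $M$ such that $\theta(C)=-1$ and no point created so far maps nontrivially to $C$. This set is finite, as in the proof of Proposition 4.5.

First saturate. As long as $X^-\ne0$, choose a simple quotient $N$ of $X^-$ of rank $-1$ and projective dimension one, make the extension of type II at $N$, and saturate again. We show that $|\Omega(X^-)|$ drops in each round.

Put $M=X^-$. Since $X/M$ is nonnegative, the negative part of any base change of $X$ is the negative part of the base change of $M$. A tame map cannot increase $|\Omega(M)|$, by (4.2). It remains to treat the extension of type II. Put $M_1=(FM)^-$. By Lemma 5.1 we have $N\in\Omega(M)$, so it suffices to embed $\Omega(M_1)$ in $\Omega(M)\setminus\{N\}$.

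Every quotient $H$ of $FM$ has the form $FC/S^i$ with $C$ a quotient of $M$. Put $\bar C=C/\operatorname{soc}_NC$. By (3.1),
$$\theta(H)=\theta(\bar C)-i. \tag{5.1}$$
Since $\bar C$ is negative, $\theta(H)\ge0$ forces $\bar C=0$ and $i=0$. Therefore $FM/M_1\cong G^j$ for some $j$.

Now let $C'=M_1/Y$ belong to $\Omega(M_1)$, and take $H=FM/Y$. This is an extension of $G^j$ by $C'$, so it has rank $-1$. The space $\operatorname{Hom}(G,H)=\operatorname{Hom}(N,C)$ has dimension $h=h(C)$. It embeds in $\operatorname{Hom}(G,G^j)$ because $\operatorname{Hom}(G,C')=0$. So the images of $G$ form a submodule $G^h\subseteq H$ that meets $C'$ trivially.

The module $\bar H=H/G^h$ is a quotient of $F\bar C$ and contains $C'\ne0$. Hence $\bar C\ne0$, and (5.1) gives $\theta(\bar C)=-1$ and $i=0$. Thus $\bar H=F\bar C$. Since $\bar H$ has rank $-1$, formula (3.1) gives $h(\bar C)=0$. In particular $\bar C\not\cong N$. Moreover $Y$ is the kernel of $M_1\to F\bar C$, so $\bar C$ determines $C'$.

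Finally, let $G_0$ be an earlier point. A map $G_0\to\bar C$ induces a map $FG_0\to\bar H$. Its composite to $\bar H/C'\cong G^{j-h}$ vanishes, because $\operatorname{Hom}(FG_0,G)=\operatorname{Hom}(G_0,N)=0$ by Lemma 5.1. So it lands in $C'$ and is zero. Hence $\bar C\in\Omega(M)\setminus\{N\}$, as required. ∎

## 6 The ascending chain condition

We now carry out the construction. Let $\Lambda_0=k\times k$, with indecomposable projectives $P$ and $I$ of rank one. This ring is ranked, and
$$u=2[P]-[I]$$
has rank one and is not effective.

For a projective $A$, the *free step at $A$* is the removal step for $N=0$ presented by the projection $P\oplus A\to P$. Here we keep the name $P$ for its base changes. By countability and Proposition 5.2, there is a sequence of steps $\Lambda_0\to\Lambda_1\to\cdots$ such that:

1. every left or right module over any $\Lambda_n$ eventually becomes nonnegative;
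2. for every projective $A$ over any $\Lambda_n$, the free step at $A$ occurs infinitely often.

The direct limit $\Lambda_\infty$ is a ring with local units. Its finitely presented modules, and the maps between them, come from finite stages. We write $X_m$ and $X_\infty$ for base changes of $X$.

Let $X$ be nonnegative. Then $X$ embeds in $X_\infty$. By condition 1, every finitely generated submodule of $X_\infty$ is $Y_\infty$ for some $Y\subseteq X_m$ with $X_m/Y$ nonnegative. If $X$ is semistable, so is this $Y$.

**Lemma 6.1.** *If $X$ is semistable, then $X_\infty$ is Noetherian of Krull dimension at most one.*

*Proof.* Call a submodule $K$ of a semistable module $X$ a *core* if

- $K$ is nonzero and semistable,
- $K$ lies in every nonzero semistable submodule of $X$, and
- $X/K$ has a finite filtration by points.

A stable module is its own core. We claim that the existence of a core is preserved by every step.

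Under a tame map, or an extension of type II on the other side, all semistable submodules are induced. So the base change of $K$ is a core.

Consider an extension of type II at $N$ on the same side. Put $j=\dim_\Delta\operatorname{Hom}(K,N)$. The universal map $K\to N^j$ is surjective, since $N$ is simple. Let $K'$ be the kernel of $FK\to G^j$. It is semistable, and it is nonzero because $K\not\cong N^j$. The quotient $FX/K'$ is filtered by points.

Let $Y\ne0$ be a semistable submodule of $FX$. By Lemma 3.2, $Y$ is the kernel of a map $FV''\to G^i$, where $0\ne V''\subseteq X$ has rank $\theta(Y)=0$. So $V''\supseteq K$, and $FK\subseteq FV''\subseteq FX$. The restriction $FK\to G^i$ factors through $G^j$, so $Y\supseteq K'$. This proves the claim.

If $X$ is a stable point, then $j=0$ by Lemma 5.1. So points remain stable at every stage, and they become simple over $\Lambda_\infty$.

To prove the lemma, we may assume that $X$ is stable, since base change is exact on semistable modules. Every nonzero submodule of $X_\infty$ then contains the base change of the core of some $X_m$. So every proper quotient of $X_\infty$ has finite length. ∎

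**Proposition 6.2.** *Every finitely generated left or right $\Lambda_\infty$-module is Noetherian of Krull dimension at most two.*

*Proof.* Each $\Lambda_n$ is a direct sum of projectives of rank one, so it suffices to treat $A_\infty$ for such a projective $A$. A nonzero finitely generated submodule is $Y_\infty$ with $0\ne Y\subseteq A_m$ and $A_m/Y$ nonnegative. Since $\theta(Y)\ge1$, the quotient $A_m/Y$ is semistable. By Lemma 6.1, every proper quotient of $A_\infty$ is Noetherian of Krull dimension at most one. ∎

## 7 Proof of Theorem 1.1

Put
$$R=\operatorname{End}(P_\infty)=\bigcup_m\operatorname{End}(P_m).$$
By Lemma 2.3(a), $R$ is a domain. It is a corner $e\Lambda_\infty e$, so its lattices of one-sided ideals embed in the submodule lattices of $e\Lambda_\infty$ and $\Lambda_\infty e$. By Proposition 6.2, $R$ is left and right Noetherian, of Krull dimension at most two on each side.

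Simplicity comes from the free steps. In the free step $\Lambda\to\Gamma$ at $A$, the two projections of $P\oplus A$ define maps $\sigma\colon S\to FP$ and $\zeta\colon S\to FA$. Over $\Gamma$ we obtain a map $z=\zeta\sigma^{-1}\colon P\to A$.

**Lemma 7.1.** *If $x_1,\dots,x_j\in\operatorname{Hom}(A,X)$ are linearly independent over $k$, then $(x_1z,\dots,x_jz)\colon P^j\otimes\Gamma\to X\otimes\Gamma$ is injective.*

*Proof.* The maps $x_i\zeta$ embed $S^j$ in $FX$. The image is the span $U$ of the elements $(0,x_i)\in\operatorname{Hom}(P\oplus A,X)$. By (4.3), $FX/U$ is $T$-free, since $(\varphi,0)\in U$ forces $\varphi=0$. By Proposition 4.1(a), the embedding survives the localization. ∎

*Simplicity.* Let $0\ne d\in R$, and let $A$ be a projective over some $\Lambda_n$. Let $A'\subseteq A_\infty$ be the sum of the images of all maps $yd$ with $y\colon P_\infty\to A_\infty$. We claim that $A'=A_\infty$.

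Suppose not. By Proposition 6.2, $A_\infty/A'$ is finitely presented. So the quotient map comes from a nonzero map $x\colon A_m\to X$ with $X$ nonnegative, at a stage where $d$ is also defined. At a later free step at $A$, the map $xz$ is injective by Lemma 7.1, so $xzd\ne0$. This remains true in the limit because $X$ is nonnegative. But the image of $zd$ lies in $A'$, a contradiction.

For $A=P$, the claim gives $RdR=R$, so $R$ is simple. For $d=1$, it shows that $P_\infty$ is a generator. Hence $\operatorname{Hom}(P_\infty,-)$ is an equivalence between $\Lambda_\infty$-modules and $R$-modules. Every finitely generated module comes from a nonnegative one, whose projective resolution stays exact. Therefore $\operatorname{gldim}R\le2$.

*The centre.* Let $c\in R\setminus k$, and take a late free step at $P$. By Lemma 7.1, the map $(z,cz)\colon P^2\to P$ is injective. It sends $(c,-1)$ to $zc-cz$, so $c$ is not central.

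*The ideals.* The projective $R$-module $\mathfrak a=\operatorname{Hom}(P_\infty,I_\infty)$ is isomorphic to a right ideal. Indeed, $I_\infty$ is a summand of a power of $P_\infty$, and any nonzero map $I_\infty\to P_\infty$ is injective by Lemma 2.3(a).

If $\mathfrak a$ had two generators, then $I_\infty$ would be a summand of $P_\infty^2$. This would already hold over some $\Lambda_n$, making $u=2[P]-[I]$ effective there. But no step makes $u$ effective. So $\mathfrak a$ cannot be generated by two elements. Its dual $\mathfrak a^*$ is isomorphic to a projective left ideal. It is not a summand of $R^2$ either, so it too needs more than two generators.

*The dimensions.* By Stafford's bound [15, Cor. 1.5], neither Krull dimension of $R$ can be at most one. A hereditary Noetherian prime ring has Krull dimension at most one [12, §§5.4, 6.2], so $R$ is not hereditary. This proves Theorem 1.1. ∎

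**Corollary 7.2.** *The ring $R$ has the following properties.*

*(a) It has a finitely generated torsion module that is not cyclic.*

*(b) There is $0\ne d\in R$ such that $dR+FdR\ne R$ for every $F\in R$.*

*(c) It has a projective module of rank two with no nonzero free summand.*

*Proof.* By Stafford's bound, $\mathfrak a$ has three generators. Let $x$ be one of them. The torsion module $M=\mathfrak a/xR$ is not cyclic, since otherwise $\mathfrak a$ would have two generators. This proves (a).

Let $t_1,t_2$ generate $M$. By the Ore condition they have a common annihilator $d\ne0$. We use Stafford's argument, as in [1]. If $1=dr+Fds$, then
$$(t_1+t_2F)\,ds=t_2(1-dr)=t_2,$$
so $t_1+t_2F$ generates $M$. This is impossible, which proves (b).

For (c), write $R^3\cong\mathfrak a\oplus J$. A decomposition $J\cong R\oplus J'$ would come from a finite stage and give $[J']=u$ there. ∎

## 8 Generalizations and open questions

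The proof used only two facts about the initial ring: it is ranked, and it is a direct sum of projectives of rank one. It also preserves all non-effective classes of rank one at once. Starting from $k^m$, we therefore obtain a simple Noetherian domain with $m$ projective right ideals, none of which is a quotient of the direct sum of two copies of another.

The finiteness of $k$ is essential to the method. If $X$ is stable, then $X\oplus X$ contains a copy of $X$ for every point of $\mathbb P^1(k)$, so (R3) fails over an infinite field. Our construction says nothing about characteristic zero, and we do not claim that $R$ is finitely generated as an algebra.

Two questions remain. Is Stafford's bound $n+1$ attained in every Krull dimension $n$? Is there a simple Noetherian ring with no bound at all on the number of generators of its right ideals? To adapt our method, one would have to keep modules of rank below $-1$ alive and adjoin syzygies to modules that are not simple. Lemma 3.2 does not cover that case.
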